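\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@\z@{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmi}{Theorem}
\newtheorem*{cori}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{M}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
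\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\LG}{{^L}\!G}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\WDP}{\mathsf{WDP}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tp}{top}

\title{Perverse Hecke eigensheaves for Arthur parameters on the moduli space of Weil--Deligne parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every Arthur parameter of a quasi-split $p$-adic group we attach an ind-coherent sheaf on the stack of Weil--Deligne parameters. We show that it is a Hecke eigensheaf with sheared eigenvalue, that it is perverse, and that its neutral stalk is measured by the microlocal multiplicities which define Adams--Barbasch--Vogan packets. This is the spectral form of Fargues's eigensheaf conjecture for Arthur parameters, as expected by Bertoloni Meli and Koshikawa. The main tool is a vanishing theorem for $\SL_2$-equivariant Hodge modules. It also shows that the generalized coherent Springer sheaves of central weight are maximal Cohen--Macaulay.
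\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\paragraph{Motivation} Let $G$ be a quasi-split reductive group over a $p$-adic field $F$. Bertoloni Meli, Imai and Youcis \cite{BMIY} turned the passage from $L$-parameters to Weil--Deligne parameters into a morphism of moduli spaces $\mathsf{JM}\colon\mathsf{LP}_G\to\WDP_G$. They proved that it is an isomorphism over a dense open subset and over the discrete locus.

The parameters of non-tempered automorphic forms lead away from this well-behaved part of $\WDP_G$. An \emph{Arthur parameter} is a homomorphism
\[
\psi\colon W_F\times\SL_2(\C)\times\SL_2(\C)\to\LG
\]
over $W_F$ which is continuous and bounded on $W_F$ and algebraic on the other factors. Applying the Jacobson--Morozov map to both copies of $\SL_2$ gives a Weil--Deligne parameter $(\lambda,N)$ and a second nilpotent element $e$. The latter is a linear form on the obstruction space of $\WDP_G$ at $(\lambda,N)$. So a non-tempered Arthur parameter is a singular point of $\WDP_G$ together with a singular codirection, in the sense of \cite{AG}.

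Fargues \cite{Far} conjectured that every discrete $L$-parameter is the eigenvalue of a perverse Hecke eigensheaf on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve, with the $L$-packet as its stalk at the trivial bundle. Under the conjectural equivalence of Fargues--Scholze \cite{FS}
\begin{equation}\label{eq:FS}
D(\Bun_G)\simeq\IndCoh(\Par_G),\qquad \Par_G=[\WDP_G/\wh G],
\end{equation}
this eigensheaf is a skyscraper. For an Arthur parameter one expects a perverse eigensheaf whose stalk is the Arthur packet, and whose eigenvalue is \emph{sheared}, that is, spread over several cohomological degrees by the second $\SL_2$ (cf.\@ \cite{BSV}). The basic example is the constant sheaf on $\Bun_G$. Such sheaves also appear in the expected description of the intersection cohomology of Igusa stacks \cite{CHZ}.

Bertoloni Meli and Koshikawa introduced spectral eigensheaves for Arthur parameters in \cite{Kos}. In \cite{BMK} they constructed generators of $\IndCoh(\Par_G)$ by means of which perversity can be expressed on the spectral side. In \cite[\S1.2.3]{BMK} they state, as expectations still to be established there, that the eigensheaves are perverse and that their neutral stalks are related to the Adams--Barbasch--Vogan (ABV) packets of \cite{CFMMX}. In this article we construct eigensheaves with these properties, for all $G$ and all $\psi$.

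\medskip

\paragraph{Statement of main results} The generators in question are the spectral Eisenstein series $\Eis_\sP\mc C$, where $\sP$ is a parabolic subgroup of $G$ and $\mc C$ is the universal unramified twist of a cuspidal sheaf for its Levi quotient. They are also called \emph{generalized coherent Springer sheaves}. Each $\mc C$ has a central weight $\chi$. See \S\ref{ss:cusp} for the definitions.

\begin{thmi}[see Proposition \ref{prop:eigen}, Theorem \ref{thm:perverse} and Proposition \ref{prop:ABV}]\label{thmi:main}
For every Arthur parameter $\psi$ there is a non-zero object $\mc F_\psi$ of $\IndCoh(\Par_G)$, with an action of $S_\psi=Z_{\wh G}(\psi)$, having the following properties.
\begin{enumerate}
\item It is a Hecke eigensheaf whose eigenvalue is $(\lambda,N)$, sheared by the second $\SL_2$.
\item For every coherent $\mc G$ the complex $\RHom(\mc G,\mc F_\psi)$ has finite-dimensional total cohomology.
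\item It is perverse: $\RHom(\Eis_\sP\mc C,\mc F_\psi)$ lies in degrees $\leqslant0$ if $\chi$ is dominant, and in degrees $\geqslant0$ if $\chi$ is antidominant.
\item If $\chi=0$, the dimension of $\Hom(\Eis_\sP\mc C,\mc F_\psi)$ is the microlocal multiplicity at $\psi$ of the corresponding Lusztig complex on the Vogan variety of $\lambda$.
\end{enumerate}
\end{thmi}

The substance of the theorem is (3). The theorem is unconditional, and there is no restriction on $p$ or on the ramification of $G$ and $\psi$. Only its transfer to $\Bun_G$ requires a hypothesis.

\begin{cori}[see Remark \ref{rem:Bun}]
Suppose that \eqref{eq:FS} holds, compatibly with Hecke operators and with the generators above. Then every Arthur parameter is the sheared eigenvalue of a non-zero perverse universally locally acyclic Hecke eigensheaf on $\Bun_G$.
\end{cori}

The estimate behind (3) is of interest even when $e=0$.

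\begin{thmi}[see Theorem \ref{thm:CM}]\label{thmi:CM}
If $\chi$ is antidominant, then $\Eis_\sP\mc C$ lies in degrees $\leqslant0$. If $\chi$ is central in $G$, then $\Eis_\sP\mc C$ is a maximal Cohen--Macaulay sheaf in degree $0$.
\end{thmi}

For the Iwahori block this is due to Propp \cite{Propp}; see also \cite{Zhu} for the tame case. Concentration in degree $0$ for $\sP=G$ is part of \cite[Theorem 1.1.6]{BMK}.

The proof has three steps. We first let the equation defining Weil--Deligne parameters degenerate to the equation $[x,y]=0$. We then identify the limit of $\Eis_\sP\mc C$ with the graded de Rham complex of a Hodge module. This requires showing that the Hodge filtration on a cuspidal sheaf is the order filtration (Proposition \ref{prop:Hodge}). In the limit the second $\SL_2$ of $\psi$ becomes a symmetry of the whole situation, and perversity turns into a Kodaira-type vanishing theorem for de Rham complexes twisted by a nilpotent vector field (Theorem \ref{thm:vanishing}).

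Several ideas are borrowed. The use of linear Koszul duality \cite{MR} to compare sheaves on $\Par_G$ with filtered $\mc D$-modules comes from \cite{BCHN}, and is developed for cuspidal sheaves in \cite{BMK}. Ginzburg \cite{Gin} applied Hodge modules to the commuting variety, which is our limit when the Levi subgroup is a torus and $\chi=e=0$. The grading on the Koszul complex of a nilpotent vector field goes back to Akyildiz and Carrell \cite{AC}, and Lemma \ref{lem:weights} is Teleman's argument \cite{Tel}. Proposition \ref{prop:Hodge} is analogous to a theorem of Davis and Vilonen on tempered Hodge modules \cite{DV}.

\medskip

\paragraph{Future directions} Three matters are not treated here. Our construction of $\mc F_\psi$ is self-contained, and we do not compare it with that of \cite{Kos}. The eigenproperty is proved in the homotopy category, without higher coherences. Finally, (4) gives the dimensions of the Hecke modules attached to the neutral stalk, but we do not compute the Hecke action on them.

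\medskip

\paragraph{Notation and conventions}
\begin{itemize}
\item We work over $\C$, which we identify with $\overline{\mathbb Q}_\ell$, and we use the $L$-group form of $\WDP_G$.
\item $(e_0,h_0,f_0)$ is the standard basis of $\mf{sl}_2$, and $r^+=\max(r,0)$.
\item Reductive Lie algebras carry a fixed non-degenerate invariant form $(\ ,\ )$.
\item $\Coh$ denotes bounded coherent complexes with quasi-compact support, and $\D$ is Grothendieck duality, normalized by $\D\mc O=\mc O$.
\item $\tp C$ is the supremum of the degrees in which the complex $C$ has non-zero cohomology.
\item $\mc D$-modules are right modules. A Hodge module is a direct summand of the complexification of a polarizable Hodge module in the sense of \cite{Saito}.
\end{itemize}

\section{Some preliminaries on the moduli space of Weil--Deligne parameters}

In this section we define perversity and reduce the objects involved to graded Lie algebras.

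\subsection{Local models}\label{ss:local}

Let $\lambda\colon W_F\to\LG$ be a Frobenius semi-simple parameter. Write $\lambda(w)=\lambda_c(w)\|w\|^\eta$ for its polar decomposition, so that $\lambda_c$ is bounded and $\eta\in\wh{\mf g}$ is semi-simple with real eigenvalues. Put
\[
\h_i=\{y\in\wh{\mf g}:\Ad(\lambda(w))y=\|w\|^iy\text{ for all }w\},\qquad \h=\bigoplus_{i\in\mathbb Z}\h_i.
\]
Then $\h$ is the Lie algebra of the connected centralizer $H$ of $\lambda_c$ and $\exp(2\pi\sqrt{-1}\,\eta)$, a reductive group, and its grading is given by $\ad\eta$. The group $H_0=Z_H(\eta)=Z_{\wh G}(\lambda)^\circ$ has finitely many orbits on the \emph{Vogan variety} $\h_1$. Hence
\[
X=\{(x,y)\in\h_0\times\h_1:[x,y]=0\}
\]
is a complete intersection of dimension $\dim\h_0$, with equivariantly trivial canonical bundle. We regard complexes on $X$ as dg-modules over its Koszul algebra. They thus carry anticommuting operators $\epsilon_z$ of degree $-1$, linear in $z\in\h_{-1}$, such that $d\epsilon_z+\epsilon_zd=(z,[x,y])$.

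Let $\wh X$ be the base change of $X$ to the completed local ring of $\h_0/\!/H_0$ at $0$. Multiplying the value of $\lambda$ at Frobenius by $\exp(x)$, and taking $y$ as the monodromy operator, defines a morphism
\begin{equation}\label{eq:chart}
[\wh X/Z_{\wh G}(\lambda)]\to\Par_G .
\end{equation}
It is flat, and formally \'etale along $x=0$ (cf.\@ \cite{BCHN} and \cite[\S1.3.2]{BMK}). Indeed, the tangent complex of $\Par_G$ at $(\lambda,y)$ is the total complex of the square formed by $\ad y$, $\mathrm{Fr}-1$ and $q^{-1}\mathrm{Fr}-1$ on the inertia invariants of $\wh{\mf g}$, and only the eigenspaces $\h_0$ and $\h_1$ contribute to it. The same argument applies to the derived stack of parameters valued in a parabolic subgroup. Every point of $\Par_G$ specializes to a point of the form $(\lambda,0)$.

\subsection{Cuspidal data and perversity}\label{ss:cusp}

Let a connected reductive group $K$ act linearly on $V$ with finitely many orbits, and assume that $\dim K=\dim V$. Let $\alpha$ run over the weights of $V$, with multiplicity, and $\beta$ over the roots of $K$. We call a representation $\rho$ of $K$ \emph{small} if
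\begin{equation}\label{eq:small}
\varpi(\nu)+\sum_\beta\beta(\nu)^+<\sum_\alpha(-\alpha(\nu))^+
\end{equation}
for all weights $\varpi$ of $\rho$ and all non-zero real cocharacters $\nu$ of a maximal torus. Replacing $\nu$ by $-\nu$ shows that $\rho^\vee=\rho^*\otimes\det V^*$ is then small as well.

Let $\sP$ be a parabolic subgroup of $G$ with Levi quotient $\sL$, and let $Z$ be the identity component of $Z(\wh\sL)^{W_F}$. A \emph{cuspidal datum} for $\sL$ consists of
\begin{itemize}
\item the semi-simple part $\lambda_\sL$ of a discrete Weil--Deligne parameter for $\sL$, with Vogan variety $V$,
\item an irreducible representation $\rho$ of $Z_{\wh\sL}(\lambda_\sL)$ which is small for $K=(Z_{\wh\sL}(\lambda_\sL)\cap\wh\sL^{\mathrm{der}})^\circ$.
\end{itemize}
Here discrete means that the centralizer is finite modulo $Z$, so $\dim K=\dim V$. Twisting by unramified characters with values in $Z$ gives a finite morphism $Z\times[V/Z_{\wh\sL}(\lambda_\sL)]\to\Par_\sL$. We call the direct image $\mc C$ of $\rho\otimes\mc O$ a \emph{cuspidal generator}.

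The \emph{central weight} $\chi$ of $\mc C$ is the character by which $Z$ acts on $\rho$. We view it as a Galois-invariant rational character of $\wh\sL$. It is \emph{dominant}, \emph{antidominant} or \emph{central} if its pairings with the coroots of the unipotent radical of $\wh\sP$ are all $\geqslant0$, all $\leqslant0$, or all $0$. The functor $\Eis_\sP$ is pullback followed by direct image along the derived correspondence $\Par_\sL\leftarrow\Par_\sP\to\Par_G$.

\begin{defn}
An object $\mc F$ of $\IndCoh(\Par_G)$ is \emph{perverse} if, for all $\sP$ and all cuspidal generators $\mc C$, the complex $\RHom(\Eis_\sP\mc C,\mc F)$ lies in degrees $\leqslant0$ when $\chi$ is dominant, and in degrees $\geqslant0$ when $\chi$ is antidominant.
\end{defn}

\begin{rem}\label{rem:Bun}
By \cite[Theorem 1.1.7]{BMK}, every simple cuspidal sheaf on $\Par_\sL$ is the direct image of a bundle $\rho\otimes\mc O_V$ on the Vogan variety of a discrete parameter. Its smallness follows from the polytope criterion of loc.\@ cit. As that criterion is stated in an unramified graded setting, we prove the implication we need in general in Proposition \ref{prop:small}.

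The expected compatibility of \eqref{eq:FS} with the generators is the following (see \cite[\S1.1]{BMK}). If $b\in B(G)$ and $\Pi$ is one of Bernstein's projective generators for $G_b(F)$, then $i^{\mathrm{ren}}_{b\sharp}\Pi$ (resp.\@ $i^{\mathrm{ren}}_{b!}\Pi$) corresponds to a direct summand of some $\Eis_\sP\mc C$ with $\chi$ dominant (resp.\@ antidominant). By adjunction, a perverse $\mc F$ then gives a sheaf on $\Bun_G$ with renormalized stalks in degrees $\leqslant0$ and renormalized costalks in degrees $\geqslant0$. This is perversity on $\Bun_G$ \cite[\S1.2]{Han}. Likewise Theorem \ref{thmi:main}(2) says that all stalks are admissible, which is universal local acyclicity. The Corollary of the introduction follows.
\end{rem}

\subsection{Eisenstein series in the local model}

A \emph{cuspidal pair} $(P,\rho)$ in $H$ consists of a parabolic subgroup $P=LU$ with $\eta\in\mf l$ and a representation $\rho$ of $L_0=L\cap H_0$, subject to the following conditions. Put
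\[
V=\mf l_1,\qquad\mf k=\mf l_0\cap[\mf l,\mf l],\qquad\mf z=\text{the centre of }\mf l .
\]
We require that $\dim\mf k=\dim V$, that $Z(L)^\circ$ act on $\rho$ by a character $\chi$, and that $\rho$ be small for the connected subgroup $K$ with Lie algebra $\mf k$. Dominance of $\chi$ is defined as before.

The bracket maps $(\mf z+\mf u_0)\times\mf p_1$ to $\mf u_1$. Using the resulting Koszul differential we define an equivariant coherent complex on $X$ by
\[
\mc E(P,\rho)=R\Gamma\Big(H_0/P_0,\ \rho\otimes\mc O\big((\mf z+\mf u_0)\times\mf p_1\big)\otimes\ext(\mf u_1^*[1])\Big).
\]
The operators $\epsilon_z$ act through $\h_{-1}=\h_1^*\to\mf u_1^*$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item The pullback of $\Eis_\sP\mc C$ to $[\wh X/H_0]$ is a finite direct sum of pullbacks of complexes $\mc E(P,\rho)$. Their central weights are dominant (resp.\@ antidominant, resp.\@ zero) if that of $\mc C$ is.
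\item We have $\D\mc E(P,\rho)\simeq\mc E(P,\rho^\vee)$, and $\rho^\vee$ has central weight $-\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\lambda$-fixed points of $\wh G/\wh\sP$ form a finite disjoint union of flag varieties $H_0/P_0$. By \S\ref{ss:local}, the base change of $\Par_\sP$ to $\wh X$ is accordingly the disjoint union of the derived schemes $H_0\times^{P_0}\{(x,y)\in\mf p_0\times\mf p_1:[x,y]=0\}$, base changed to $\wh X$. For each of them we may conjugate so that $\lambda$ has values in ${^L}\sL$. Then $P=\wh\sP\cap H$ and $L=\wh\sL\cap H$.

In the local model for $\sL$ at $\lambda$, the sheaf $\mc C$ is a finite, possibly empty, sum of sheaves $\rho\otimes\mc O(\mathrm{Lie}(Z)\times V)$. If the sum is non-empty, discreteness gives $Z=Z(L)^\circ$ and $\dim\mf k=\dim V$. Pulling back adds the variables in $\mf u_0\times\mf u_1$ and the equations in $\mf u_1$. This proves (1).

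The derived scheme defining $\mc E(P,\rho)$ has virtual dimension $2\dim\mf u_0+\dim\mf z+\dim V=\dim X$. Its canonical bundle is $\det\mf p_1^*\otimes\det\mf u_1=\det V^*$. So (2) is Grothendieck duality.
\end{proof}

\subsection{Sheared fibres}\label{ss:shear}

Let $\Gm$ act linearly on a vector space $\A$, and let $W$ be a function of weight $2$. Let $\mc G$ be an equivariant complex on $\A$ with bounded coherent cohomology. Suppose that $\mc G$ has an $\mc O$-linear operator $\epsilon$ of degree $-1$ and weight $2$, with $\epsilon^2=0$ and $d\epsilon+\epsilon d=W$. Up to quasi-isomorphism we may take $\mc G$ to be a bounded complex of vector bundles.

The \emph{total degree} is the cohomological degree plus the weight. Signs are always governed by the cohomological degree. For a fixed point $p\in\A$ we define the \emph{sheared fibre}
\[
\Phi_p(\mc G)=(\mc G\otimes\C_p,\ d+\epsilon).
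\]
It is a finite complex for the total degree, and filtering by weight shows that it is well defined up to quasi-isomorphism. Whenever a differential such as $d+\epsilon$ is present, $\tp$ refers to the total degree.

We write $c(\A)$ for the largest total degree occurring in $\ext(\A^*[1])$. This number is additive in direct sums.

\section{The eigensheaf of an Arthur parameter}

In this section we construct $\mc F_\psi$ and prove parts (1) and (2) of Theorem \ref{thmi:main}.

\subsection{The Jacobson--Morozov map for Arthur parameters}

Fix $\psi$ and put
\begin{gather*}
\lambda(w)=\psi(w,d_w,d_w),\qquad d_w=\mathrm{diag}(\|w\|^{1/2},\|w\|^{-1/2}),\\
N=d\psi(e_0,0),\qquad e=d\psi(0,f_0),\qquad h=-d\psi(0,h_0).
\end{gather*}
In the notation of \S\ref{ss:local} we have $\lambda_c=\psi|_{W_F}$, $N\in\h_1$, $e\in\h_{-1}$ and $h\in\h_0$. Moreover $[h,e]=2e$ and $[h,N]=[e,N]=0$. Weights will refer to the cocharacter $h$. For an $H_0$-equivariant coherent complex $\mc G$ on $X$ or $\wh X$, we write $\Phi(\mc G)$ for its sheared fibre at $(0,N)\in\h_0\times\h_1$ with respect to $\epsilon_e$.

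Superscripts will denote centralizers. Choose a complement $\mf m$ of $\h_0^{N,e}$ in $\h_0$ which is stable under $S_\psi$ and $h$.

\begin{lem}\label{lem:open}
We have $\dim\mf m=\dim\h_1$, and $\ad e$ induces an isomorphism from $\h_0^N/\h_0^{N,e}$ to $\h_{-1}^N=(\h_1/[\h_0,N])^*$.
\end{lem}

\begin{proof}
As a representation of $\SL_2\times\SL_2$, the space $\h$ is a sum of representations $\mathrm{Sym}^a\boxtimes\mathrm{Sym}^b$ with $a\equiv b\bmod2$. Such a summand contributes $1$ to both $\dim\h_0-\dim\h_1$ and $\dim\h_0^{N,e}$ if $a=b$, and $0$ to both otherwise. This gives the first claim. The map in the second is injective, and by the first claim its source and target have equal dimension.
\end{proof}

Thus the $H_0$-orbit of $(N,e)$ is open in the conormal bundle of $H_0N$, as in \cite{CFMMX}.

\subsection{Construction of the eigensheaf}

Place the linear functions of $z\in\h_{-1}$ in cohomological degree $2$, and set
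\[
\kappa(\mc G)=\mc G\otimes\mc O(\h_{-1})\otimes\ext(\h_0[-1]),\qquad\text{with differential }\ d+\epsilon_z+\iota_{[y,z]}-x\wedge{} .
\]
Here $\iota$ denotes contraction. The differential has square zero because $(z,[x,y])=(x,[y,z])$. By Tate's resolution, $\kappa(\mc G)=\RHom_X(\mc O_{\{0\}\times\h_1},\mc G)$.

Exterior multiplication makes $\kappa(\mc G)$ a dg-module over
\[
\mc R=\big(\mc O(\h_1\times\h_{-1})\otimes\ext(\mf m[-1]),\ \iota_{[y,z]}\big).
\]
Evaluation at $(N,e)$ is a homomorphism $\mc R\to\C$ which preserves the total degree. Passing to total degrees, we define
\[
\mu_\psi(\mc G)=\big(\kappa(\mc G)\otimes^L_{\mc R}\C\big)\otimes\det(\h_0^N)^*[\dim\h_0^N].
\]

\begin{prop}\label{prop:mu}
There is a functorial isomorphism
\begin{equation}\label{eq:mu}
\Phi(\mc G)\simeq\mu_\psi(\mc G)\otimes\ext(\h_1^*[1]).
\end{equation}
In particular $\mu_\psi(\mc G)$ has finite-dimensional cohomology. Moreover $\dim H^i\mu_\psi(\D\mc G)=\dim H^{-i}\mu_\psi(\mc G)$.
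\end{prop}

\begin{proof}
The functions $(a,[y,z])$, for $a$ in a basis of $\mf m$, have independent differentials at $(N,e)$, because their Hamiltonian vector fields are independent there. Let $B$ be the homogeneous localization of $\mc O(\h_1\times\h_{-1})$ at this point. After localizing, $\mc R$ is quasi-isomorphic to the quotient $\bar B$ of $B$ by part of a regular system of parameters. Therefore the $\mc R$-module $\mc R\otimes^L_B\C$ is a direct sum of shifts of $\C$, with multiplicity space $\ext(\mf m[-1])$. It follows that
\[
\big(\kappa(\mc G)\otimes^L_{\mc R}\C\big)\otimes\ext(\mf m[-1])\simeq\kappa(\mc G)\otimes^L_B\C\simeq\Phi(\mc G)[-\dim\h_0].
\]
The last step holds because $x\wedge{}$ is the dual Koszul differential for $x=0$.

By Lemma \ref{lem:open}, the space $\mf m[-1]$ with its total grading is the direct sum of $[\h_0,N][-1]$ and $(\h_1/[\h_0,N])^*[1]$. Hence
\[
\ext(\mf m[-1])\simeq\ext(\h_1^*[1])\otimes\det[\h_0,N]\,\big[-\dim[\h_0,N]\big].
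\]
Since $[\h_0,N]=\h_0/\h_0^N$ and $\det\h_0$ has weight $0$, this gives \eqref{eq:mu}.

As $X$ is cut out by equations in $\h_1$, the cohomology of $\Phi(\D\mc G)$ is that of $\Phi(\mc G)^*\otimes\det\h_1^*[\dim\h_1]$. The space $\ext(\h_1^*[1])$ is invariant under the same duality. Dividing Poincar\'e polynomials proves the last claim.
\end{proof}

Composing with pullback along \eqref{eq:chart}, we obtain an exact functor $\mu_\psi$ on $\Coh(\Par_G)$, with an action of $S_\psi$. Since $\IndCoh(\Par_G)$ is the ind-completion of $\Coh(\Par_G)$, the following definition makes sense.

\begin{defn}
The sheaf $\mc F_\psi$ is the object of $\IndCoh(\Par_G)$ such that $\RHom(\mc G,\mc F_\psi)=\mu_\psi(\mc G)^*$ for all coherent $\mc G$.
\end{defn}

An algebraic representation $E$ of $\LG$ gives a vector bundle $\underline E$ on $\Par_G$ with a tautological Weil--Deligne action. The Hecke operator of $E$ is the tensor product with $\underline E$. Let $E_i$ be the subspace of $E$ of weight $i$.

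\begin{prop}\label{prop:eigen}
The sheaf $\mc F_\psi$ is non-zero and satisfies Theorem \ref{thmi:main}(2). There are isomorphisms
\[
\underline E\otimes\mc F_\psi\simeq\bigoplus_iE_i\otimes\mc F_\psi[-i],
\]
natural in $E$ and compatible with tensor products. Under them each $w\in W_F$ acts by $\lambda(w)$, and the monodromy operator acts by $N$.
\end{prop}

\begin{proof}
The complex $\kappa(\mc O_{\{0\}\times\h_1})$ has $d=\epsilon_z=x=0$, so its fibre at $(N,e)$ is $\ext(\h_0[-1])$ with zero differential. Thus $\mc F_\psi\neq0$. Finiteness is part of Proposition \ref{prop:mu}.

By construction $\mu_\psi(\underline E\otimes\mc G)=E\otimes\mu_\psi(\mc G)$, where $E$ is graded by weight. This gives the isomorphisms. The tautological operators are matrices of functions on $\wh X$. On $\Phi(\underline E\otimes\mc G)$ they act through their values at $(0,N)$. The same is then true on the functorial direct summand $\mu_\psi$ provided by \eqref{eq:mu}.
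\end{proof}

\begin{eg}
Let $\wh G=\SL_2$, and let $\psi$ be the identity on the second $\SL_2$ and trivial on the other factors. Then $X=\{xy=0\}$ and $N=0$. There are two $\lambda$-stable Borel subgroups. One contributes the line bundle $\chi\otimes\mc O_X$, which $\mu_\psi$ kills. The other has $\mf u=\C e$ and contributes $\chi\otimes\mc O_{\{y=0\}}$. Its contribution to $\RHom(\Eis_\sP\mc C,\mc F_\psi)$ is a line in degree $-\chi(h)$. These are the degrees of the renormalized stalks and costalks of the constant sheaf on $\Bun_G$.
\end{eg}

\section{A vanishing theorem for \texorpdfstring{$\SL_2$}{SL2}-equivariant Hodge modules}

This section is independent of the preceding ones. For a Hodge module $\sM$ on a smooth variety $Y$ we write
\[
\DR(\sM)=\big(\gr^F\sM\otimes\ext(T_Y[1]),\ \partial\big)
\]
for the sum of all the graded pieces of its de Rham complex. It lies in degrees $\leqslant0$.

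We use the following results of Saito and Laumon \cite{Saito,Lau}. For a projective morphism $f$, the filtered direct image $f_*\sM$ is strict and is the direct sum of its shifted cohomology modules $\mc H^jf_*\sM$. These are Hodge modules, and $Rf_*\DR(\sM)=\DR(f_*\sM)$. Hodge modules decompose by strict support, and the filtered dual of a Hodge module is a Hodge module.

Suppose that a connected group acts on $Y$. We call $\sM$ \emph{geometric} if it is a direct summand of some $\mc H^jf_*\C_{\wt Y}$, where $\wt Y$ is smooth and quasi-projective and $f\colon\wt Y\to Y$ is projective and equivariant. Such a module is equivariant, with its filtration.

If the group contains $\SL_2$, put $e=e_0$ and $h=h_0$. Exterior multiplication by the vector field $e$ is an operator $\iota_e$ on $\DR(\sM)$ of degree $-1$ and weight $2$. It anticommutes with $\partial$, since the symbol of $e$ kills $\gr^F\sM$.

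\begin{thm}\label{thm:vanishing}
Let $T=\Gm$, and let $A=A'\oplus A''$ be a representation of $\SL_2\times T$. Assume that $T$ acts trivially on $A'$, and with positive weights on the linear functions on $A''$. Let $\pi\colon Y\to A\setminus A'$ be an equivariant projective morphism from a smooth variety, and let $\sM$ be a geometric Hodge module on $Y$ with $\mc H^j\pi_*\sM=0$ for $j>0$.

Let $E$ be the part of $R\Gamma(Y,\DR(\sM))$ on which $T$ has a given weight $k>0$. Then $(E,\partial+\iota_e)$ has no cohomology in positive total degree.
\end{thm}

\subsection{Weights of local cohomology}

For a cocharacter $\gamma$ acting on a vector space $\A$, let $\A_{\gamma\geqslant0}$ be the sum of the non-negative weight spaces.

\begin{lem}\label{lem:weights}
Let a torus act linearly on $\A$. Let $g$ be an equivariant projective morphism from a smooth variety to an invariant open subset of $\A$, and let $\sM$ be geometric on its source. Let $\sM^j$ be the intermediate extension to $\A$ of $\mc H^jg_*\sM$. Then, for every cocharacter $\gamma$, the cohomology of $\DR(\sM^j)$ with supports in $\A_{\gamma\geqslant0}$ has $\gamma$-weights $\leqslant0$.
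\end{lem}

\begin{proof}
By equivariant completion and resolution, together with the decomposition theorem, $\sM^j$ is a summand of some $\mc H^if_*\C_{\wt Y}$ with $f\colon\wt Y\to\A$ projective and equivariant and $\wt Y$ smooth. It therefore suffices to treat the cohomology of $\Omega^p_{\wt Y}$ with supports in $f^{-1}(\A_{\gamma\geqslant0})$.

This set consists of the points $y$ for which $\lim_{s\to0}\gamma(s)y$ exists. It is filtered by the Bia{\l}ynicki-Birula cells of the fixed components $S$. Write $T_{\wt Y}|_S=T_S\oplus T_+\oplus T_-$ according to the sign of the weights. The local cohomology along the cell of $S$ has a filtration whose associated graded is, up to shift,
\[
R\Gamma\big(S,\ \mathrm{Sym}\,T_+^*\otimes\mathrm{Sym}\,T_-\otimes\det T_-\otimes\Omega^p_{\wt Y}|_S\big).
\]
The two symmetric algebras and $\det T_-\otimes\Omega^p_{\wt Y}|_S$ all have weights $\leqslant0$.
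\end{proof}

\subsection{The proof of Theorem \ref{thm:vanishing}}

We represent $E$ by a bounded complex of algebraic representations of $\SL_2$, with an equivariant action of $\ext\mf{sl}_2$. In particular the action of $e\in\mf{sl}_2$ commutes with $\partial+\iota_e$. For $n\geqslant1$, let $E_{\geqslant n}$ be the sum of the weight spaces of weights $n,n+2,\dots$, and let $E^e_{\geqslant n}$ be the kernel of $e$ on it. These are subcomplexes for $\partial+\iota_e$. In the first three steps we show that
\begin{equation}\label{eq:hw}
\tp E^e_{\geqslant n}\leqslant n-1 .
\end{equation}

\medskip

\noindent\textbf{Step 1:} We interpret $E^e_{\geqslant n}$ as equivariant cohomology for the group $\Ga=\exp(\C e)$. Let $u$ and $\vartheta$ be variables of weight $-2$ and of degrees $2$ and $1$. Consider the complex of sheaves
\[
\mc K=\big(\DR(\sM)\otimes\C[u]\otimes\ext\vartheta,\ \ \partial+u\,\iota_e+\vartheta\,e\big).
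\]
The part of $R\Gamma(Y,\mc K)$ of weight $(n,k)$ for $(h,T)$ is the shifted cone of the surjection $e\colon E_{\geqslant n}\to E_{\geqslant n+2}$. It is thus quasi-isomorphic to $E^e_{\geqslant n}$, an element of total degree $i$ being placed in degree $i-n$. So we must show that $H^i(Y,\mc K)_{n,k}=0$ for $i\geqslant0$.

\medskip

\noindent\textbf{Step 2:} Let $A^s=A\setminus A_{h\geqslant0}$, and let $Y^s\subseteq Y$ be its preimage. We claim that we may replace $Y$ by $Y^s$. As $u$ and $\vartheta$ have negative weight, it suffices to show that the cohomology of $\DR(\sM)$ with supports in $Y\setminus Y^s$ vanishes in all weights $(n',k)$ with $n'>0$.

Apply Lemma \ref{lem:weights} to $\pi$. We need the same vanishing for the cohomology of $\DR(\sM^j)$ with supports in the locally closed set $A_{h\geqslant0}\setminus A'$. It holds for supports in $A_{h\geqslant0}$, by the lemma with $\gamma=h$. It holds for supports in $A_{h\geqslant0}\cap A'$, by the lemma with $\gamma=(h,m)$ and $m\gg0$. The long exact sequence of local cohomology gives the claim.

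\medskip

\noindent\textbf{Step 3:} We pass to the quotient by $\Ga$. Let
\[
\bar A=\Spec\mc O(A)^{\Ga}=(A\times\C^2)/\!/\SL_2 ,
\]
and let $v\in\C^2$ be a highest weight vector. All $\Ga$-invariants of positive weight vanish at $a\in A$ if and only if the orbit closure of $(a,v)$ meets $A\times\{0\}$. By the Hilbert--Mumford criterion this happens if and only if $a\in A_{h\geqslant0}$. All $\Ga$-fixed vectors lie in $A_{h\geqslant0}$. Hence $\SL_2$ acts freely over the complement of the fixed locus $\bar A^h$, and $A^s\to\bar A\setminus\bar A^h$ is a $\Ga$-torsor. The preimage of $\bar A^T$ under this torsor is $A^s\cap A'$, as one sees by contracting $A''$.

Embed $\bar A$ in a vector space $\A$ by homogeneous generators. These have non-negative weights for both $h$ and $T$. Then $\bar Y=Y^s/\Ga$ is a smooth variety with a projective morphism
\[
g\colon\bar Y\to\A^\circ=\A\setminus(\A^h\cup\A^T).
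\]
The module $\sM|_{Y^s}$ is the pullback, shifted by $[1]$, of a Hodge module $\bar\sM$ on $\bar Y$. The latter is geometric for the two-dimensional torus, and $\mc H^jg_*\bar\sM=0$ for $j>0$. Pullback of forms identifies the direct image of $\mc K|_{Y^s}$ on $\bar Y$ with $\DR(\bar\sM)[1]$. This may be checked where the torsor is trivial, and there it reduces to the case of $\Ga$ acting on itself.

It remains to see that $H^i(\bar Y,\DR(\bar\sM))_{n,k}=0$ for $i>0$. Apply Lemma \ref{lem:weights} to $g$ and the cocharacters $(h,0)$, $(0,1)$ and $(h,1)$. The corresponding subspaces are $\A^h$, $\A^T$ and their intersection. By the Mayer--Vietoris sequence,
\[
H^i(\A^\circ,\DR(\bar\sM^j))_{n,k}=H^i(\A,\DR(\bar\sM^j))_{n,k}.
\]
The right side vanishes for $i>0$ because $\A$ is affine. Since only $j\leqslant0$ occur, \eqref{eq:hw} follows.

\medskip

\noindent\textbf{Step 4:} We treat the direct summand $E^{\mathrm{odd}}$ of $E$ on which the weights of $h$ are odd. The subcomplexes $\ker(e^{m+1})$, for $m\geqslant0$, form an exhaustive increasing filtration of it. Let $n$ be the least odd integer $\geqslant m$. By the representation theory of $\SL_2$, the operator $e^m$ is an isomorphism of complexes
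\[
\ker(e^{m+1})/\ker(e^m)\xrightarrow{\ \sim\ }E^e_{\geqslant n},
\]
and it raises total degrees by $2m$. By \eqref{eq:hw}, the left side has cohomology only in total degrees at most $n-1-2m\leqslant-m$. Hence $\tp E^{\mathrm{odd}}\leqslant0$.

\medskip

\noindent\textbf{Step 5:} For the even part, replace $Y$ by $Y\times\C^2$, the space $A'$ by $A'\oplus\C^2$, and $\sM$ by its external product with the constant Hodge module. This replaces $E$ by its tensor product with $(\Omega^\bullet(\C^2)[2],\iota_e)$.

Let $a$ be the $\Ga$-invariant coordinate on $\C^2$. The form $da$ is a cocycle of weight $1$ and total degree $0$. It is not a coboundary, since every coboundary is divisible by $a$. A non-zero class in the even part of $E$ therefore gives a non-zero class of the same total degree in the odd part of the product. Step 4 for the product completes the proof.\qed

\section{The Hodge filtration on a cuspidal sheaf}

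Let $K$, $V$ and a small representation $\rho$ be as at the start of \S\ref{ss:cusp}. Let $V^\circ=Kv_0$ be the open orbit. The orbit map $K\to V^\circ$ is finite \'etale, so $V^\circ$ is affine. Let $\Lambda\subseteq T^*V$ be the zero scheme of the moment map. It is a finite union of conormal bundles, and hence a complete intersection.

Consider the equivariant $\mc D$-module $\sM_\rho=\rho\otimes_{U(\mf k)}\mc D_V$, filtered by the order of differential operators. The associated graded of its Chevalley--Eilenberg complex is the Koszul complex of the moment map. This complex is therefore a strict filtered free resolution, and
\begin{equation}\label{eq:gr}
\gr\sM_\rho=\rho\otimes\mc O_\Lambda .
\end{equation}
Dualizing the resolution shows that the filtered dual of $\sM_\rho$ is $\sM_{\rho^\vee}$. Here and below we ignore overall shifts of filtrations.

\begin{prop}\label{prop:Hodge}
The filtered $\mc D$-module $\sM_\rho$ is a geometric Hodge module. It is the $*$-extension of its restriction to $V^\circ$.
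\end{prop}

Smallness enters through the following estimate.

\begin{lem}\label{lem:L2}
For $r\in\rho$ and $C>0$, the function $g\mapsto|g^{-1}r|^2$ is integrable over $\{g\in K:|gv_0|\leqslant C\}$.
\end{lem}

\begin{proof}
Let $K_c$ be a maximal compact subgroup, and use $K_c$-invariant norms. Write $g=k'\exp(\nu)k$, with $k,k'\in K_c$ and $\nu$ in a closed Weyl chamber. The density of Haar measure in these coordinates is $O(\exp(2\sum\beta(\nu)^+))$.

We bound the measure of $\Sigma_\nu=\{k\in K_c:|\exp(\nu)kv_0|\leqslant C\}$. Choose a solvable Iwasawa complement of $K_c$ whose unipotent part is contracted by the chamber, and a compact neighbourhood $\Omega$ of $1$ in it. The sets $\exp(\nu)\Omega\exp(-\nu)$ are uniformly bounded. So there is a constant $C'$, independent of $\nu$, such that
\[
\Omega\,\Sigma_\nu v_0\subseteq\{v\in V:|v|\leqslant C',\ |\exp(\nu)v|\leqslant C'\}.
\]
The right side has volume $O(\exp(-2\sum\alpha(\nu)^+))$. The map $\Omega\times K_c\to V$ has finite fibres of bounded size, and its Jacobian is bounded below. The measure of $\Sigma_\nu$ therefore satisfies the same bound.

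The integral is thus at most a constant times
\[
\int\max_\varpi\ \exp2\Big(-\varpi(\nu)+\sum_\beta\beta(\nu)^+-\sum_\alpha\alpha(\nu)^+\Big)\,d\nu .
\]
The exponent is continuous and homogeneous in $\nu$. It is negative for $\nu\neq0$, by \eqref{eq:small} applied to $-\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Hodge}]
The pullback of $\sM_\rho$ to $K$ is $\rho\otimes\omega_K$. The generator $r\in\rho$ becomes the form $g^{-1}r\,dg$, where $dg$ is an invariant algebraic volume form. Thus $\sM_\rho|_{V^\circ}$ corresponds to a local system with finite monodromy, and its filtration has a single jump.

Let $\mathscr I_\rho$ be the intermediate extension of this local system as a Hodge module. Extend $K\to V^\circ$ to an equivariant projective morphism $f\colon\wt V\to V$ with $\wt V$ smooth. Then $\mathscr I_\rho$ is a summand of $\rho\otimes\mc H^0f_*\C_{\wt V}[\dim V]$, so it is geometric. Its lowest Hodge piece consists of the sections of $\rho\otimes f_*\omega_{\wt V}$ which are invariant under the covering group. By Lemma \ref{lem:L2} the forms $g^{-1}r\,dg$ are locally square integrable on $\wt V$, and hence regular. We obtain a filtered morphism $\sM_\rho\to\mathscr I_\rho$ which is a filtered isomorphism over $V^\circ$.

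Do the same for $\rho^\vee$ and dualize. This gives a filtered morphism $\mathscr I_\rho\to\sM_\rho$, again a filtered isomorphism over $V^\circ$. The composite endomorphism of $\mathscr I_\rho$ is invertible. Its inverse is a polynomial in it, and so is filtered. Hence $\sM_\rho=\mathscr I_\rho\oplus\sM'$ as filtered modules, with $\sM'$ supported outside $V^\circ$. By \eqref{eq:gr}, $\gr\sM'$ is a vector bundle on the connected scheme $\Lambda$. It vanishes over $V^\circ$, so $\sM'=0$.

Finally, $\Hom(\sM_\rho,-)=\Hom_K(\rho,\Gamma(V,-))$ is exact on coherent equivariant $\mc D$-modules, all of which are holonomic. So $\sM_\rho$ is projective in this category. Being dual to $\sM_{\rho^\vee}$, it is also injective. Its inclusion into the $*$-extension from the affine open set $V^\circ$ therefore splits. That extension has no non-zero submodule supported outside $V^\circ$, so the inclusion is an equality.
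\end{proof}

\section{Perversity and the neutral stalk}

In this last section we combine Theorem \ref{thm:vanishing} and Proposition \ref{prop:Hodge} into an estimate for sheared fibres, and deduce the main theorems.

\subsection{The main estimate}

\begin{thm}\label{thm:estimate}
Let $(P,\rho)$ be a cuspidal pair in $H$ with $\chi$ antidominant. Let $\theta\colon\SL_2\to H$ be a homomorphism, possibly trivial, such that $e=d\theta(e_0)\in\h_{-1}$ and $h=d\theta(h_0)\in\h_0$. Let $N\in\h_1$ commute with $h$. Then the sheared fibre with respect to $\epsilon_e$ satisfies
\[
\tp\Phi_{(0,N)}(\mc E(P,\rho))\leqslant c(\h_1).
\]
\end{thm}

\begin{proof}
We may assume that $\chi\neq0$. Indeed, replacing $H$ by $H\times\Gm$, and twisting $\rho$ by the standard character, changes neither side. Let $\mf z_\chi$ be the kernel of $\chi$ on $\mf z$, and let $\chi^\vee\in\mf z$ correspond to $\chi$ under the invariant form.

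Let $\mc E_\chi$ be defined like $\mc E=\mc E(P,\rho)$, with $\mf z_\chi$ in place of $\mf z$. It is the cone of multiplication by the linear function $\chi$ on $\mc E$. This function has total degree $0$ and vanishes on the support of the fibre over $x=0$. So it acts nilpotently on the cohomology of $\Phi_{(0,N)}(\mc E)$, and it is not surjective in the top degree. It therefore suffices to prove the bound for $\mc E_\chi$.

\medskip

\noindent\textbf{Step 1: a degeneration.} Let $Q\subseteq P$ be the parabolic subgroup with Lie algebra $\mf l_{\leqslant0}+\mf u$. Its Levi factor is $L_0$ and its nilradical is $\mf n=\mf l_{<0}+\mf u$. Define $Q$-stable subspaces of $\h$ by
\[
\mf c=\mf n+\mf k+\C\chi^\vee,\qquad\mf d=\mf c+V,\qquad\text{so that}\quad\mf c^\perp=\mf n+\mf z_\chi .
\]
Consider the $Q$-stable vector space
\[
\mc S=\{(t,x,y)\in\C\times\h\times\h:\ x\in t\eta+\mf c^\perp,\ y\in\mf d\}.
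\]
On $\mc S$ the expression $[x,y]-ty$ has values in $\mf c$. This holds because $[\mf c^\perp,\mf d]\subseteq\mf c$ and $\ad\eta$ is the identity on $V$. With the corresponding Koszul differential, put
\[
\mc G=R\Gamma\big(H/Q,\ \rho\otimes\mc O(\mc S)\otimes\ext(\mf c^*[1])\big).
\]
This is a coherent complex on $\C\times\h\times\h$. The image of $e$ under $\h=\h^*\to\mf c^*$ gives an operator $\epsilon$ as in \S\ref{ss:shear}, for the function $W=(e,[x,y]-ty)$.

The points $p(t)=(t,t\eta,tN)$ are fixed by $h$. By homogeneity, the cohomology of $\Phi_{p(t)}(\mc G)$ is the same for all $t\neq0$. Semicontinuity therefore gives
\begin{equation}\label{eq:semi}
\tp\Phi_{p(1)}(\mc G)\leqslant\tp\Phi_{p(0)}(\mc G).
\end{equation}

\medskip

\noindent\textbf{Step 2: the fibre at $t=1$.} Let $\Sigma$ be the open subset of $\eta+\h_0$ on which $\ad x$ is invertible on $\h_{\neq0}$ and $\ad x-1$ is invertible on $\h_{\neq1}$. It contains $\eta$ and is transversal to the adjoint orbits. Its preimage in $H\times^Q(\eta+\mf c^\perp)$ is thus smooth of dimension $2\dim\mf u_0+\dim\mf z_\chi$. The part of $H_0\times^{P_0}(\eta+\mf z_\chi+\mf u_0)$ lying over $\Sigma$ is a closed subvariety of this preimage of the same dimension. So it is a connected component.

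On this component the equation $[x,y]-y=0$ splits according to the grading. For $i\neq1$ we have $\mf d_i=\mf c_i$, and the equation in degree $i$ says that $y_i=0$. In degree $1$ we have $\mf d_1=\mf p_1$ and $\mf c_1=\mf u_1$, and the equation is $[x-\eta,y_1]=0$. Only this last equation is involved in $\epsilon$, since $e\in\h_{-1}$.

After translating by $\eta$, the restriction of $\mc G$ to $\{1\}\times\Sigma\times\h$ therefore has as a direct summand the external product of $\mc E_\chi$ with the skyscraper at $0\in\h_{\neq1}$. Consequently
\begin{equation}\label{eq:t1}
\tp\Phi_{(0,N)}(\mc E_\chi)+c(\h_{\neq1})\leqslant\tp\Phi_{p(1)}(\mc G).
\end{equation}

\medskip

\noindent\textbf{Step 3: a Hodge module.} As $\chi$ is antidominant, there is an irreducible representation $A''$ of $H$ with a non-zero vector $v$ on which $P$ acts by $-m\chi$, for some $m>0$. Let $P'=L'U'$ be the stabilizer of the line $\C v$, where $L\subseteq L'$. Let $R'$ be the identity component of the stabilizer of $v$. Then $R=Q\cap R'$ is a parabolic subgroup of $R'$, so it is connected. Its Lie algebra is $\mf r=\mf n+\mf k+\mf z_\chi$.

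Put $A'=\h$ and $A=A'\oplus A''$, and let
\[
\pi\colon Y=H/R\times\h\to A\setminus A',\qquad(gR,y)\mapsto(y,gv).
\]
This morphism is projective, since $Hv$ is closed in $A''\setminus\{0\}$. Choose a central cocharacter $\tau$ of $L'$ with $k=-\langle\chi,\tau\rangle>0$. Let $T=\Gm$ act on $H/R$ by $gR\mapsto g\tau(s)^{-1}R$. Then $\pi$ is equivariant for $H\times T$, where $T$ acts trivially on $A'$ and with weight $mk$ on the linear functions on $A''$. We let $\SL_2$ act through $\theta$.

The group $R$ acts on $V=\mf d/\mf c$ and on $\rho$ through a reductive quotient with Lie algebra $\mf k$. Apply Proposition \ref{prop:Hodge} to this quotient. Pull $\sM_\rho$ back to $\mf d$, spread it out over $H\times^R\mf d$, and push it forward along the closed embedding of this variety in $Y$. With the appropriate shift, the result is a Hodge module $\sM$ on $Y$. It is geometric for $H\times T$, as one sees from the variety $H\times^R(\mf d\times_V\wt V)$.

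We claim that $\mc H^j\pi_*\sM=0$ for $j>0$. The map $H/R'\to Hv$ is finite. By equivariance it thus suffices to consider the direct image along $R'\times^R\mf d\to\mf p'$. As $\mf u'\subseteq\mf c$, this direct image is pulled back from $\mf l'$. On $\mf l'$, after replacing $L'$ by an isogenous group, it is the parabolic induction from $\mf l$ of the direct image along
\[
L\times^{Q\cap L}(\mf d\cap\mf l)\to\mf l .
\]
Parabolic induction of equivariant sheaves on reductive Lie algebras is exact for the perverse $t$-structure \cite{Gun,BYD}. Our sheaf is a $*$-extension from the open subset defined by $V^\circ$, by Proposition \ref{prop:Hodge}. By Artin vanishing it is enough to show that this open subset is affine.

Complete $v_0\in V^\circ$ to a graded $\mf{sl}_2$-triple $(v_0,h_L,f_L)$ in $\mf l$. The element $\eta-h_L/2$ of $\mf l_0$ centralizes $v_0$, so it lies in $\mf z$. The grading of $\mf l$ is therefore half of the Dynkin grading of $v_0$. By \cite[Lemma 2.1]{GG}, the action map $\exp(\mf l_{<0})\times(v_0+\mf l^{f_L})\to v_0+\mf l_{\leqslant0}$ is an isomorphism. Hence
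\[
L\times^{Q\cap L}(V^\circ+\mf l_{\leqslant0})\cong L\times^{Z_{L_0}(v_0)}(v_0+\mf l^{f_L}).
\]
This variety is affine because $Z_{L_0}(v_0)$ is reductive. Our open subset is closed in it, which proves the claim.

\medskip

\noindent\textbf{Step 4: the fibre at $t=0$.} Regard $x$ as a cotangent vector to $\h$ at $y$. By \eqref{eq:gr}, the sheaf $\gr^F\sM$ on $H/R\times T^*\h$ is induced from the $R$-equivariant sheaf $\rho\otimes\mc O_\Gamma$. Here $\Gamma\subseteq\mf c^\perp\times\mf d$ is the complete intersection on which the $\mf k$-component of $[x,y]$ vanishes. No further twist appears: the factors $\omega_{H/R}=\det\mf n$ and $\omega_{\mf d/V}=\det\mf n^*$, which arise in pulling back right modules, cancel.

On $\Gamma$ the bracket $[x,y]$ lies in $\mf r^\perp=\mf n+\C\chi^\vee$, which is the cotangent space of $H/R$. Up to sign, the symbols of vector fields on $H/R$ act on $\gr^F\sM$ by pairing with it. Now use the exact sequence
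\[
0\to\mf r^\perp\to\mf c\to\mf k\to0 .
\]
It shows that the Koszul complex defining $\mc G|_{t=0}$, pulled back to $H/R$, is quasi-isomorphic to the relative de Rham complex $\gr^F\sM\otimes\ext(T_{H/R}[1])$. The operator $\epsilon$ becomes exterior multiplication by the vector field $e$ on $H/R$. Descending from $H/R$ to $H/Q$ means taking $T$-invariants. As $T$ acts on $\rho$ with weight $-k$ in $\mc G$, and trivially in $\sM$, this picks out the part of weight $k$.

Next restrict to $x=0$, where $W|_{t=0}$ vanishes. We compute the restriction with the Koszul resolution $\ext(T_\h[1])$ of the zero section, on which the vector field $e$ on $\h$ gives a homotopy for $-W$. The result is the full de Rham complex of $Y$, with the operator $\iota_e$. Thus
\[
(\mc G|_{t=0,\,x=0},\ d+\epsilon)\simeq(E,\ \partial+\iota_e),
\]
with $E$ as in Theorem \ref{thm:vanishing}. By that theorem and Step 3, this complex has $\tp\leqslant0$.

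Finally, restricting to $y=0$ tensors it with $\ext(\h^*[1])$, with a Koszul differential. Filtering by exterior degree gives
\[
\tp\Phi_{p(0)}(\mc G)\leqslant c(\h)=c(\h_1)+c(\h_{\neq1}).
\]
Together with \eqref{eq:semi} and \eqref{eq:t1}, this proves the theorem.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{thm}\label{thm:perverse}
For every Arthur parameter $\psi$ the sheaf $\mc F_\psi$ is perverse.
\end{thm}

\begin{proof}
Let $(P,\rho)$ be a cuspidal pair. If $\chi$ is antidominant, then Theorem \ref{thm:estimate} and \eqref{eq:mu} give
\[
\tp\mu_\psi(\mc E(P,\rho))=\tp\Phi(\mc E(P,\rho))-c(\h_1)\leqslant0 .
\]
If $\chi$ is dominant, apply this to $\rho^\vee$. By Lemma \ref{lem:local}(2) and Proposition \ref{prop:mu}, the complex $\mu_\psi(\mc E(P,\rho))$ then lies in degrees $\geqslant0$. By Lemma \ref{lem:local}(1), $\RHom(\Eis_\sP\mc C,\mc F_\psi)$ is a direct sum of duals of such complexes.
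\end{proof}

\begin{thm}\label{thm:CM}
If $\chi$ is antidominant, then $\Eis_\sP\mc C$ lies in degrees $\leqslant0$. If $\chi$ is central, then it is a maximal Cohen--Macaulay sheaf in degree $0$.
\end{thm}

\begin{proof}
We may check this in the local models, and so for the complexes $\mc E=\mc E(P,\rho)$. Take $\theta$ trivial and $N=0$ in Theorem \ref{thm:estimate}. It says that the derived fibre of $\mc E$ at the origin of $\h_0\times\h_1$ lies in degrees $\leqslant0$. As $\mc E$ is equivariant under dilation, Nakayama's lemma gives the first claim.

If $\chi$ is central, then both $\mc E$ and $\D\mc E$ lie in degrees $\leqslant0$. Each is the $\mc O_X$-dual of the other, so both lie in degree $0$. On the Gorenstein scheme $X$ this is the Cohen--Macaulay property.
\end{proof}

\subsection{The neutral stalk}

Let $(P,\rho)$ be a cuspidal pair with $\chi=0$. Then $\sM_\rho$ is $L_0$-equivariant. Pull it back to $H_0\times^{P_0}\mf p_1$, and let $\mc I(P,\rho)$ be its direct image on $\h_1$. This is the induced complex of Lusztig \cite{Lus}.

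For an equivariant perverse sheaf $\mc P$ on $\h_1$, let $m_\psi(\mc P)$ be the multiplicity of the conormal bundle of $H_0N$ in its characteristic cycle. The ABV packet of $\psi$ is indexed by the simple equivariant perverse sheaves with $m_\psi(\mc P)\neq0$ \cite{CFMMX}.

\begin{prop}\label{prop:ABV}
If $\chi=0$, then $\mu_\psi(\mc E(P,\rho))$ is concentrated in degree $0$, and its dimension is $\sum_jm_\psi(\mc H^j\mc I(P,\rho))$.
\end{prop}

Summing over the pairs of Lemma \ref{lem:local}(1) gives Theorem \ref{thmi:main}(4).

\begin{proof}
The first claim was shown in the proof of Theorem \ref{thm:perverse}. For the second we compute $\kappa(\mc E(P,\rho))$, working over $H_0/P_0$ before taking cohomology.

The operator $\epsilon_z$ on $\ext\mf u_1^*$ is the dual Koszul differential for the condition $z\in\mf u_1^\perp=\mf p_{-1}$. So the projection to $\det\mf u_1^*\otimes\mc O(\mf p_{-1})$ is a quasi-isomorphism. After this projection $[y,z]$ is orthogonal to $\mf z+\mf u_0$, and $x\wedge{}$ is the dual Koszul differential for $x=0$. So we may next restrict to the multiples of $\det(\mf z+\mf u_0)$ in $\ext\h_0$, placed at $x=0$. Up to regrading, we find
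\begin{equation}\label{eq:kappa}
\kappa(\mc E(P,\rho))\simeq R\Gamma\big(H_0/P_0,\ \rho\otimes\det\mf u_0\otimes\det\mf u_1^*\otimes\mathrm{Kos}\big).
\end{equation}
Here $\mathrm{Kos}$ is the Koszul complex of the bracket $\mf p_1\times\mf p_{-1}\to\h_0\cap(\mf z+\mf u_0)^\perp=\mf k+\mf u_0$.

As in Step 4 of the proof of Theorem \ref{thm:estimate}, the right side of \eqref{eq:kappa} is the direct image of a relative graded de Rham complex. By strictness its cohomology is $\bigoplus_j\gr^F\mc H^j\mc I(P,\rho)$. Near $(N,e)$ the ring $\bar B$ from the proof of Proposition \ref{prop:mu} is the structure sheaf of the orbit $H_0(N,e)$. By equivariance the cohomology is free over $\bar B$, of rank $\sum_jm_\psi(\mc H^j\mc I(P,\rho))$. Tensoring with $\C$ over $\bar B$ gives the result.
\end{proof}

\subsection{Cuspidal sheaves are small}

We finish with the fact promised in Remark \ref{rem:Bun}. Its hypothesis is the definition of cuspidality in \cite{BMK}.

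\begin{prop}\label{prop:small}
Let $\lambda$ be the semi-simple part of a discrete parameter for $G$, with Vogan variety $V$. Let $\mc C_0$ be the direct image of $\rho\otimes\mc O_V$ on $\Par_G$. Suppose that $\RHom(\Eis_\sP\mc G,\mc C_0)=0$ for all proper $\sP$ and all coherent $\mc G$ of dominant central weight. Then $\rho$ is small.
\end{prop}

\begin{proof}
Let $\phi(\nu)$ be the maximum over $\varpi$ of the left side of \eqref{eq:small} minus the right side. Suppose that $\phi$ is not negative away from $0$. Choose a unit vector $\nu$ for the Killing form at which $\phi$ attains its maximum $a\geqslant0$.

The cocharacter $\nu$ defines a proper parabolic subgroup $\sP$ with Levi factor $\sL$, and a parabolic subgroup $P=LU$ of $H$. The number $a$ is the highest $\nu$-weight of $\rho'=\rho\otimes\det\mf u_0\otimes\det(V/\mf p_1)$. Let $\sigma$ be the corresponding weight space. Varying $\nu$ in the centre of $\wh\sL$ and using maximality, we see that the central weight of $\sigma$ is $a(\nu,-)$ modulo the centre of $\wh G$. So it is dominant.

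Let $\mc G$ be the direct image of $\sigma\otimes\mc O_{\mf l_1}$ on $\Par_\sL$. The computations of Lemma \ref{lem:local} and \eqref{eq:kappa} apply to $\mc G$, up to shifts, with $\mf z$ replaced by $0$. Recall that $\kappa=\RHom_X(\mc O_V,-)$. It follows that $\RHom(\Eis_\sP\mc G,\mc C_0)=\RHom(\D\mc C_0,\D\Eis_\sP\mc G)$ has, up to regrading, the direct summand
\[
R\Gamma\big(Z_{\wh\sP}(\lambda),\ \sigma^*\otimes\rho'\otimes\mathrm{Kos}\big).
\]
The $\nu$-weights of $\sigma^*\otimes\rho'$, of $\mathrm{Kos}$, and of the cochains of $\mf u_0$ are all $\leqslant0$. So only their parts of weight zero contribute. Among these the identity of $\sigma$ gives a non-zero class, which contradicts the hypothesis.
\end{proof}

\end{document}
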